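\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[Partial regularity in a variable direction]{A one-component partial regularity criterion with a variable direction for the Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the interior regularity of a suitable weak solution of the three-dimensional Navier--Stokes equations is controlled by a single component $u\cdot e$ of the velocity, where the unit vector $e$ may depend on space and time. If $e$ is H\"older continuous with any exponent $\alpha>1/3$, then smallness of $u\cdot e$ in $L^3$ on one cylinder implies regularity. The same holds when $e$ is the normal to an arbitrary stationary $C^1$ foliation. Both results rest on a one-point criterion which is scale invariant up to a logarithm and needs no scale-invariant bound on the other components.
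\end{abstract}

\maketitle

\section{Introduction}

We study the interior regularity of solutions of the Navier--Stokes system
\begin{equation}\label{NSE}
 \partial_t u-\Delta u+\dv(u\otimes u)+\nabla p=0,\qquad \dv u=0
\end{equation}
for a velocity $u=(u_1,u_2,u_3)$ and a pressure $p$ in three space dimensions.

Following the work of Scheffer, it was proved by Caffarelli, Kohn, and Nirenberg \cite{CKN} that a suitable weak solution in $Q_1=B_1\times(-1,0)$ is bounded near the origin if $\int_{Q_1}(|u|^3+|p|^{3/2})$ is small; see also \cite{Li,LS}. Wang and Zhang \cite{WZ} showed that under the assumption
\begin{equation}\label{Mintro}
 \int_{Q_1}(|u|^3+|p|^{3/2})\,dx\,dt\le M
\end{equation}
it suffices that two components of $u$ be small. Kukavica, Rusin, and Ziane \cite{KRZ} reduced this to one component: \eqref{Mintro} and $\int_{Q_1}|u_3|^3\le\epsilon(M)$ imply regularity at the origin. For related local results, see \cite{KN,Y}.

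Other one-component criteria assume more about $u_3$ and dispense with $M$. They begin with Neustupa and Penel \cite{NP}, and include the subcritical Serrin condition of Chae and Wolf \cite{CW}, its Lorentz refinement \cite{WWZ}, the critical Sobolev and Besov conditions of \cite{CZ,HLLZ,LYZ}, and the logarithmic lower bound of \cite{CGZ}. In all of these the direction is fixed. Liu and Zhang \cite{LZ} allow it to depend on time, with the component in $L^2_t\dot H^{3/2}_x$. Directions that vary in space occur in conditions on the direction of the vorticity \cite{CF,BB}, on two components of the vorticity \cite{Mi}, and on the direction of the velocity \cite{V}.

We prove that the direction in the theorem of \cite{KRZ} may vary in space and time, and may be rough. If $e(x,t)$ is a unit vector field whose parabolic H\"older seminorm of some order $\alpha>1/3$ is at most $M$, then \eqref{Mintro} and
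\[
 \int_{Q_1}|u\cdot e|^3\,dx\,dt\le\epsilon(M,\alpha)
\]
imply regularity at the origin (Theorem~\ref{T1}). The field $e$ need not be close to a constant, and the planes $e^\perp$ need not be tangent to a family of surfaces. If they are tangent to the level sets of a function $f(x)$, then no H\"older condition is needed and $f\in C^1$ suffices (Theorem~\ref{T3}).

These statements do not follow by freezing $e$ on a small cylinder. The error this creates is proportional to the full velocity, whose scaled size may grow like a negative power of the radius. The main step is to exclude this growth. We prove in Theorem~\ref{T2} that, for an absolute constant $N$, the condition
\[
 \esssup_{-\rho^2<t<0}\frac1\rho\int_{B_\rho}|u\cdot e|^2\,dx=O\bigl(|\log\rho|^{-N}\bigr),\qquad\rho\to0,
\]
alone implies regularity at the origin. We have not found this in the literature even for constant $e$. It assumes no Type~I bound, and it involves only concentric cylinders, whereas the arguments of \cite{CW,WWZ} use slabs of fixed width.

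The proof has two ingredients. The first is a monotonicity formula for the scaled kinetic energy, which is exact if $u$ is parallel to a fixed plane. Identities derived from the pressure equation were used to bound this energy by Seregin and \v Sver\'ak \cite{SS}, under a one-sided bound on the pressure. For variable $e$ our formula contains a time derivative, so it must be averaged in time, and we need to know that little energy moves in the meantime. The second ingredient provides this. We integrate the formula against the energy density at its center, an idea borrowed from the interaction Morawetz estimates of \cite{CKSTT}. For foliations we also use the one-dimensional heat kernel weight of \cite{CW}.

We do not know whether the logarithm can be removed, or whether Theorem~\ref{T1} holds for $\alpha\le1/3$. The exponent has the following heuristic meaning. Consider a jet of width $h$ and length $h^{1-\alpha}$, across which the direction varies by $h^\alpha$. Convection competes with viscosity when the speed is $h^{-1-\alpha}$, and the kinetic energy is then $h^{1-3\alpha}$. The energy inequality rules out such jets exactly when $\alpha>1/3$.

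Section~\ref{sec2} contains the notation and the statements. In Section~\ref{sec3} we treat the limit system $u\cdot e=0$ by proving Theorem~\ref{T2}. Theorems~\ref{T1} and~\ref{T3} are proved in Sections~\ref{sec4} and~\ref{sec5}.

\section{The notation and the main results}\label{sec2}

Write $Q_r(x_0,t_0)=B_r(x_0)\times(t_0-r^2,t_0)$, $B_r=B_r(0)$, and $Q_r=Q_r(0,0)$. A pair $(u,p)$ is a \emph{suitable weak solution} in such a cylinder if $u\in L^\infty_tL^2_x\cap L^2_tH^1_x$, $p\in L^{3/2}$, the system \eqref{NSE} holds in distributions, and
\begin{equation}\label{LEI}
 \int|u|^2\psi\,dx\Big|_{t_1}^{t_2}+2\int_{t_1}^{t_2}\!\!\int|\nabla u|^2\psi
 \le\int_{t_1}^{t_2}\!\!\int\Bigl(|u|^2\partial_t\psi-\nabla|u|^2\cdot\nabla\psi+(|u|^2+2p)\,u\cdot\nabla\psi\Bigr)
\end{equation}
for almost all $t_1<t_2$ and all smooth $\psi\ge0$ vanishing near the lateral boundary. By mollification, \eqref{LEI} extends to continuous $\psi$ with $\nabla\psi\in L^\infty$ and $\partial_t\psi\in L^1_tL^\infty_x$. Adding an $L^{3/2}$ function of time to $p$ preserves suitability. The point $(x_0,t_0)$ is \emph{regular} if $u\in L^\infty(Q_\rho(x_0,t_0))$ for some $\rho>0$. We set
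\[
 [e]_\alpha=\sup\frac{|e(x,t)-e(y,s)|}{(|x-y|+|t-s|^{1/2})^\alpha},
\]
the supremum being taken over the domain of $e$. Our main result is the following.

\begin{Theorem}\label{T1}
For all $\alpha\in(1/3,1]$ and $M>0$ there exist $\epsilon,\kappa\in(0,1)$ with the following property. Let $(u,p)$ be a suitable weak solution in $Q_r(x_0,t_0)$, and let $e\colon Q_r(x_0,t_0)\to\mathbb S^2$ satisfy $r^\alpha[e]_\alpha\le M$. If
\begin{equation}\label{M}
 \frac1{r^2}\int_{Q_r(x_0,t_0)}(|u|^3+|p|^{3/2})\,dx\,dt\le M
\end{equation}
and
\begin{equation}\label{small}
 \frac1{r^2}\int_{Q_r(x_0,t_0)}|u\cdot e|^3\,dx\,dt\le\epsilon,
\end{equation}
then $(x_0,t_0)$ is regular, and $|u|\le(\kappa r)^{-1}$ almost everywhere in $Q_{\kappa r}(x_0,t_0)$.
\end{Theorem}

The criterion of \cite{KRZ} is the case of constant $e$. Theorem~\ref{T1} is deduced from the next statement, in which $M$ does not appear.

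\begin{Theorem}\label{T2}
There is an absolute constant $N$ with the following property. Let $(u,p)$ be a suitable weak solution in $Q_r(x_0,t_0)$, and let $e\colon Q_r(x_0,t_0)\to\mathbb S^2$ satisfy $[e]_\alpha<\infty$ for some $\alpha\in(1/3,1]$. If
\begin{equation}\label{log}
 \limsup_{\rho\to0}\;|\log\rho|^{N}\esssup_{t_0-\rho^2<t<t_0}\frac1\rho\int_{B_\rho(x_0)}|u\cdot e|^2\,dx<\infty,
\end{equation}
then $(x_0,t_0)$ is regular.
\end{Theorem}

\begin{Corollary}\label{C1}
Let $(u,p)$ and $e$ be as in Theorem~\ref{T2}, without the assumption \eqref{log}. Each of the following conditions on $Q_r(x_0,t_0)$ implies that $(x_0,t_0)$ is regular:
\begin{enumerate}
\item[(a)] $u\cdot e\in L^\infty_tL^q_x$ for some $q>3$;
\item[(b)] $|u\cdot e|\le C+C(|x-x_0|+|t-t_0|^{1/2})^\beta|u|$ for some $\beta>1/2$;
\item[(c)] for some $L>0$, the restriction of $u/|u|$ to the set $\{|u|>L\}$ has finite seminorm $[\,\cdot\,]_\alpha$.
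\end{enumerate}
\end{Corollary}

\begin{proof}
The essential supremum in \eqref{log} is $O(\rho^{2-6/q})$ in case (a) and $O(\rho^2+\rho^{2\beta-1})$ in case (b). In case (c), extend $u/|u|$ to a field $d$ on the closed cylinder with $[d]_\alpha<\infty$. If $(x_0,t_0)$ were singular, then $|d(x_0,t_0)|=1$. Take a unit vector $\nu\perp d(x_0,t_0)$. On a smaller cylinder, $e=\nu\times d/|\nu\times d|$ satisfies $[e]_\alpha<\infty$ and $|u\cdot e|\le L$. This contradicts (a).
\end{proof}

For flows that are nearly tangent to a fixed family of surfaces, continuity of the normal is enough.

\begin{Theorem}\label{T3}
Let $f\in C^1(\overline{B_1})$ with $\nabla f(0)\ne0$, and let $M>0$. There exist $\epsilon,\kappa\in(0,1)$, depending on $M$ and $f$, with the following property. If $(u,p)$ is a suitable weak solution in $Q_r(x_0,t_0)$ which satisfies \eqref{M} and
\[
 \frac1{r^2}\int_{Q_r(x_0,t_0)}\Bigl|u(x,t)\cdot(\nabla f)\Bigl(\frac{x-x_0}{r}\Bigr)\Bigr|^3\,dx\,dt\le\epsilon,
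\]
then $|u|\le(\kappa r)^{-1}$ almost everywhere in $Q_{\kappa r}(x_0,t_0)$.
\end{Theorem}

In the proofs we translate and apply the scaling $(u,p)\mapsto(\lambda u(\lambda x,\lambda^2t),\lambda^2p(\lambda x,\lambda^2t))$ so that the cylinder is $Q_1$. We use the following known facts about suitable weak solutions in $Q_1$.

\begin{enumerate}
\item[(F1)] \cite{CKN,Li,LS} There are absolute constants $\epsilon_*,C_*>0$ such that $\int_{Q_1}(|u|^3+|p|^{3/2})\le\epsilon_*$ implies $|u|\le C_*$ in $Q_{1/2}$.
\item[(F2)] \cite{KRZ} For every $M$ there is $\epsilon_{\rm KRZ}(M)>0$ such that \eqref{Mintro} and $\int_{Q_1}|u\cdot\nu|^3\le\epsilon_{\rm KRZ}(M)$, for a constant unit vector $\nu$, imply that the origin is regular.
\item[(F3)] \cite{Li} A sequence of suitable weak solutions satisfying \eqref{Mintro} has a subsequence converging to a suitable weak solution in $Q_{1/2}$, strongly in $L^3$ for the velocity and weakly in $L^{3/2}$ for the pressure.
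\item[(F4)] \cite{CKN,LS} The velocity is locally bounded in $B_1\times(-1,0]$ outside a relatively closed set of zero one-dimensional parabolic Hausdorff measure. In open sets where it is bounded, it is real analytic in $x$ \cite{Ka}.
\end{enumerate}

\section{The limit system}\label{sec3}

Letting $\epsilon\to0$ in Theorem~\ref{T1} leads to the system \eqref{NSE} with the constraint $u\cdot e=0$. Its regularity is a special case of Theorem~\ref{T2}, which we prove in this section.

Put
\[
 G(s)=-\tfrac1{16}(1-s)_+^8,\qquad W(z)=2G'(|z|^2)=(1-|z|^2)_+^7,\qquad m(z)=-\Delta\bigl(z\,G(|z|^2)\bigr),
\]
and define the scaled kinetic energy
\[
 I_\rho(y,t)=\frac1\rho\int W\Bigl(\frac{x-y}\rho\Bigr)|u(x,t)|^2\,dx .
\]
With $z=(x-y)/\rho$ we have
\begin{equation}\label{Ider}
 -\rho\,\partial_\rho I_\rho=\frac1\rho\int(W+z\cdot\nabla W)(z)\,|u|^2\,dx .
\end{equation}

\begin{Lemma}\label{Lalg}
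For a unit vector $\nu$ let $\Theta_\nu=\nu\cdot\nabla\bigl((\nu\cdot z)G(|z|^2)\bigr)$ and $\xi_\nu=(\nu\cdot m)\nu+\nabla\Theta_\nu$. Then $\dv\xi_\nu=0$, and for all $v\in\R^3$
\begin{equation}\label{alg}
 (W+z\cdot\nabla W)|v|^2\le v\otimes v:\nabla\xi_\nu+C\,|v\cdot\nu|\,|v|\,1_{B_1}(z).
\end{equation}
\end{Lemma}

\begin{proof}
By rotation, assume $\nu=(0,0,1)$. With $\Psi=z_3G(|z|^2)$ we have $\xi_\nu=\nabla\partial_3\Psi-\nu\Delta\Psi$, which is divergence free. Also $\Theta_\nu=G+2z_3^2G'$ and $W+z\cdot\nabla W=2G'+4|z|^2G''$. If $v_3=0$, then
\[
 v\otimes v:\nabla\xi_\nu=(v\cdot\nabla)^2\Theta_\nu=(2G'+4z_3^2G'')|v|^2+(4G''+8z_3^2G''')(z\cdot v)^2 .
\]
Subtracting the left side of \eqref{alg} leaves
\[
 -4G''\bigl((z_1^2+z_2^2)|v|^2-(z\cdot v)^2\bigr)+8z_3^2G'''(z\cdot v)^2,
\]
which is nonnegative because $G''\le0\le G'''$. For general $v$, the remaining terms contain the factor $v_3$ and have bounded coefficients supported in $\overline{B_1}$.
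\end{proof}

If $u\cdot\nu\equiv0$, then testing \eqref{NSE} with $\xi_\nu((x-y)/\rho)$ shows that $I_\rho$ is nondecreasing in $\rho$. We now prove an approximate version of this under the assumptions of Theorem~\ref{T2}. Let
\[
 \Lambda_j=\esssup_{-4^{-j}<t<0}I_{2^{-j}}(0,t),\qquad E_k=1+\max_{0\le j\le k}\Lambda_j .
\]
Our aim is the inequality
\begin{equation}\label{aim}
 \Lambda_{k+1}\le\Lambda_k+k^{-2}E_k\qquad\text{for all large }k .
\end{equation}
We write $X\lesssim Y$ if $X\le CY$, where $C$ may depend on $u,p,e,N$, but not on $k$ or on the points and radii chosen below. We write $X\lessapprox Y$ if $X\le k^{C_0}Y$ for all large $k$, where the exponent $C_0$ is \emph{absolute}. In particular $C_0$ does not depend on $N$, so $N$ can be chosen large compared with the finitely many such exponents that occur.

Fix a large $k$ and put
\[
 \ell=2^{-k},\qquad E=E_k,\qquad U=E^{1/2},\qquad\sigma=k^{-N/2},\qquad\tau=\sigma^{1/2}E^{-1}.
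\]
Since $u\in L^\infty_tL^2_x$, we have $E\lesssim\ell^{-1}$, and hence $\ell^2\le\tau\le1/8$. From now on $u$, $p$, and $e$ denote the rescaled functions $\ell u(\ell x,\ell^2t)$, $\ell^2p(\ell x,\ell^2t)$, and $e(\ell x,\ell^2t)$. Then
\begin{equation}\label{energy}
 \esssup_{-4<t<0}\int_{B_R}|u|^2\,dx\lesssim RE\quad\Bigl(1\le R\le\frac1{4\ell}\Bigr),\qquad\int_{Q_8}|u|^3\lesssim\ell^{-2},\qquad[e]_\alpha\lesssim\ell^\alpha .
\end{equation}

Mollify $e$ at the scale $U^{-1}$ in space and, using past values, at the scale $U^{-2}$ in time. Normalize the result to a unit vector field $n$. On $B_4\times(-1,0)$ we get
\[
 U|n-e|+|\nabla n|+U^{-1}(|\nabla^2n|+|\partial_tn|)\lesssim\ell^\alpha U^{1-\alpha}\lesssim\ell^{(3\alpha-1)/2}\lesssim\sigma .
\]
This is the only place where $\alpha>1/3$ is used. Combining this with \eqref{log} and \eqref{energy}, we obtain
\begin{equation}\label{n}
 |\nabla n|\lesssim\sigma,\qquad|\nabla^2n|+|\partial_tn|\lesssim\sigma U,\qquad\esssup_{-1<t<0}\|u\cdot n\|_{L^2(B_4)}\lesssim\sigma .
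\end{equation}

Fix $t_*\in(-1/4,0)$. For $1\le s\le2$ let
\[
 Z_s=B_s\times(t_*-s\tau,t_*),\qquad F(s)=\int_{Z_s}|u|^3\,dx\,dt .
\]

\begin{Lemma}\label{Lp}
After subtracting a function of time from $p$, we have
\begin{align}
 \int_{Q_2}|p|^{3/2}&\lesssim E^{3/2}+\int_{Q_8}|u|^3,\label{p1}\\
 \int_{t_*-2\tau}^{t_*}\|p\|_{L^1(B_4)}\,dt&\lessapprox\tau E,\label{p2}\\
 \int_{Z_s}|p||u|&\lessapprox F(s')+\sigma^{1/2}E\qquad\text{if }\ 1\le s,\quad s+\frac1{16k}\le s'\le2 .\label{p3}
\end{align}
\end{Lemma}

\begin{proof}
Let $P_R=\sum_{i,j}R_iR_j(1_{B_R}u_iu_j)$, where $R_i$ are the Riesz transforms. The function $h=p-P_8$ is harmonic in $B_8$, and we normalize $p$ so that $h(0,t)=0$. Write $h=(P_{1/(4\ell)}-P_8)+(p-P_{1/(4\ell)})$. By \eqref{energy}, the gradient of the first term is bounded on $B_4$ by $C\sum_{j\ge3}2^{-4j}2^jE\lesssim E$. The second term is the rescaling of a fixed $L^{3/2}$ function that is harmonic in $B_{1/4}$. Interior estimates therefore give, for $-4<t<0$,
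\[
 \|h(t)\|_{L^\infty(B_4)}\lesssim E+h_0(t),\qquad\|h_0\|_{L^{3/2}(-4,0)}\lesssim\ell^{5/3}.
\]
With the Calder\'on--Zygmund theorem this proves \eqref{p1}. Since $\tau\ge\ell^2$, it also gives
\begin{equation}\label{h}
 \int_{t_*-2\tau}^{t_*}\|h\|_{L^\infty(B_4)}\,dt\lesssim\tau E+\ell^{5/3}\tau^{1/3}\lesssim\tau E .
\end{equation}

Let $1/q=1/2-1/(6k)$. The norm of $R_iR_j$ on $L^{q/2}$ is $O(k)$, so
\[
 \|P_8\|_{L^1(B_4)}\lesssim k\|u\|_{L^q(B_8)}^2\lesssim kE\,\|u\|_{L^3(B_8)}^{2/k}.
\]
By H\"older's inequality and \eqref{energy}, the average of the last factor over $(t_*-2\tau,t_*)$ is at most $(C\ell^{-4})^{2/(3k)}\lesssim1$. This proves \eqref{p2}.

Finally, $|P_8-P_{s'}|\lesssim k^3E$ on $B_s$. By \eqref{h} and the Calder\'on--Zygmund theorem, $\int_{Z_s}|p||u|\lessapprox F(s')+\tau EU$. Since $\tau EU\le\sigma^{1/2}E$, we obtain \eqref{p3}.
\end{proof}

The next lemma is the approximate monotonicity formula.

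\begin{Lemma}\label{Lmon}
For $y\in B_2$, $0<\rho\le1$, and $-1<t<0$ let
\[
 V_\rho(y,t)=\int(u\cdot n)\;n\cdot m\Bigl(\frac{x-y}\rho\Bigr)\,dx .
\]
For each $\rho$, the function $V_\rho$ has a continuous representative with $\partial_tV_\rho\in L^1_tL^\infty_y$. Moreover,
\begin{equation}\label{V}
 |V_\rho|+|\nabla_yV_\rho|\lesssim\sigma
\end{equation}
and, for almost every $t$,
\begin{equation}\label{mon}
 -\rho\,\partial_\rho I_\rho\le\partial_tV_\rho+C\sigma\bigl(I_{2\rho}+\rho^{-1}+E+\|p\|_{L^1(B_4)}\bigr).
\end{equation}
\end{Lemma}

\begin{proof}
By \eqref{n} and the Cauchy--Schwarz inequality, $|V_\rho|\lesssim\sigma\rho^{3/2}$ and $|\nabla_yV_\rho|\lesssim\sigma\rho^{1/2}$. Put $z=(x-y)/\rho$, $b=(n\otimes n)m(z)$, and $T=u\otimes u+p\,\mathrm{Id}$. Testing \eqref{NSE} with $b$ gives
\begin{equation}\label{Vt}
 \partial_tV_\rho=\int u\cdot(\partial_tb+\Delta b)\,dx+\int T:\nabla b\,dx,
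\end{equation}
which implies the asserted regularity in time.

Fix $t$ and let $\nu=n(y,t)$. Write $b=(\nu\cdot m(z))\nu+b'$. Since $|n-\nu|\lesssim\sigma\rho$ on $B_\rho(y)$, we have $|\nabla b'|\lesssim\sigma1_{B_\rho(y)}$. For almost every $t$, the pressure equation $\dv\dv T=0$ gives $\int T:(\nabla^2\Theta_\nu)(z)\,dx=0$. As $\dv\xi_\nu=0$, it follows that
\[
 \int T:\nabla b\,dx=\frac1\rho\int u\otimes u:(\nabla\xi_\nu)(z)\,dx+O\bigl(\sigma E+\sigma\|p\|_{L^1(B_4)}\bigr).
\]
In view of \eqref{Ider}, \eqref{alg}, and \eqref{Vt}, two terms remain to be estimated. First,
\[
 \frac1\rho\int_{B_\rho(y)}|u\cdot\nu||u|\lesssim\sigma E+\frac1\rho\int_{B_\rho(y)}|u\cdot n||u|
 \lesssim\sigma E+\sigma\rho^{-1/2}I_{2\rho}^{1/2}\lesssim\sigma(E+\rho^{-1}+I_{2\rho}).
\]
Second, the part of $(\partial_t+\Delta)b$ in which no derivative falls on $n$ is parallel to $n$. Hence
\[
 \Bigl|\int u\cdot(\partial_tb+\Delta b)\Bigr|\lesssim\frac1{\rho^2}\int_{B_\rho(y)}|u\cdot n|+\sigma\Bigl(U+\frac1\rho\Bigr)\int_{B_\rho(y)}|u|\lesssim\sigma\rho^{-1/2}+\sigma E,
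\]
where we used $\int_{B_\rho(y)}|u|\lesssim\rho^{3/2}U$. This proves \eqref{mon}.
\end{proof}

We next show that the energy flux during a time $\tau$ is small compared with $E$. The usual interpolation inequality gives this only for times much shorter than $E^{-2}$, which would not suffice.

\begin{Lemma}\label{Lflux}
If $N$ is a sufficiently large absolute constant, then
\[
 \int_{Z_1}(|u|^3+|p||u|)\,dx\,dt\lessapprox\sigma^{1/4}E .
\]
\end{Lemma}

\begin{proof}
Let $3/2\le s<s'=s+1/(4k)\le2$. Put $s_j=s+j/(16k)$ and $Y=E+F(s')$. We claim that
\begin{equation}\label{claim}
 F(s)\lessapprox\sigma^{1/4}Y .
\end{equation}
A cutoff $\phi$ between two consecutive cylinders $Z_{s_j}$, vanishing near the bottom and the lateral boundary of the larger one, can be chosen with $0\le\phi\le1$ and $|\nabla\phi|+|\nabla^2\phi|+\tau|\partial_t\phi|\lessapprox1$. Thus \eqref{LEI}, \eqref{energy}, and \eqref{p3} give
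\begin{equation}\label{diss}
 \int_{Z_{s_3}}(|u|^3+|p||u|)+\int_{Z_{s_2}}|\nabla u|^2\lessapprox Y .
\end{equation}

Now let $\phi$ be such a cutoff for $Z_{s_2}$, with $\phi=1$ on $Z_{s_1}$, and consider the interaction functional
\[
 J_\rho=\int_{Z_2}\phi(y,t)\,|u(y,t)|^2\,I_\rho(y,t)\,dy\,dt .
\]
By \eqref{V}, the function $\psi=\phi\,(C\sigma-V_\rho)$ is nonnegative for a suitable $C$. Use it in \eqref{LEI}, starting before the support of $\phi$, and drop the nonnegative left side. With \eqref{V} and \eqref{diss}, this yields
\[
 \int_{Z_2}\phi|u|^2\partial_tV_\rho\lessapprox\sigma\int_{Z_{s_2}}\bigl(\tau^{-1}|u|^2+|u||\nabla u|+|u|^3+|p||u|\bigr)\lessapprox\sigma Y .
\]
Multiply \eqref{mon} by $\phi|u|^2$ and integrate. Using \eqref{p2} and $\tau E\le1$, we find for $\tau\le\rho\le1$ that
\[
 -\rho\,\partial_\rho J_\rho\lessapprox\sigma\bigl(Y+J_{2\rho}+\tau E\rho^{-1}+\tau E^2\bigr)\lesssim\sigma(Y+J_{2\rho}).
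\]
For $1\le\rho\le2$ we have $J_\rho\lesssim\tau E^2=\sigma^{1/2}E$. Integrate in $\rho$ and use $\log(1/\tau)\le2k$. The finite quantity $J^*=\sup_{\tau\le\rho\le2}J_\rho$ then satisfies $J^*\lessapprox\sigma^{1/2}Y+\sigma J^*$. For large $N$ the last term is absorbed, so
\begin{equation}\label{J}
 J^*\lessapprox\sigma^{1/2}Y .
\end{equation}

Let $v=\zeta u$, where $0\le\zeta(x)\le1$, $\zeta=1$ on $B_s$, $\zeta$ is supported in $B_{s_1}$, and $|\nabla\zeta|\lesssim k$. The space-time norms below are taken over $\R^3\times(t_*-s\tau,t_*)$. By \eqref{diss}, $\|\nabla v\|_{L^2}^2\lessapprox Y$. Let $v_\rho$ be the spatial mollification of $v$ with a standard kernel supported in $B_{\rho/4}$. Since $|v_\rho(x)|^2\lesssim\rho^{-3}\int_{B_{\rho/4}(x)}|v|^2$, we have at almost every time
\[
 \int|v_\rho|^4\,dx\lesssim\rho^{-3}\int|v(y)|^2\int_{B_{\rho/2}(y)}|u|^2\,dx\,dy\lesssim\rho^{-2}\int|v|^2I_\rho\,dy .
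\]
Therefore $\|v_\rho\|_{L^4}^4\lesssim\rho^{-2}J^*$ for $\tau\le\rho\le1$. Choose a dyadic number $\rho_0\in[\tau,2\tau)$ and write
\[
 v=v_1+\sum_{\substack{\rho_0\le\rho\le1/2\\ \rho\text{ dyadic}}}(v_\rho-v_{2\rho})+(v-v_{\rho_0}).
\]
The first term satisfies $\|v_1\|_{L^3}^3\lesssim\tau U^3\le\sigma^{1/2}E$. By \eqref{J}, each of the at most $2k$ terms of the sum satisfies
\[
 \|v_\rho-v_{2\rho}\|_{L^3}^3\le\|v_\rho-v_{2\rho}\|_{L^2}\|v_\rho-v_{2\rho}\|_{L^4}^2
 \lesssim\rho\|\nabla v\|_{L^2}\cdot\rho^{-1}(J^*)^{1/2}\lessapprox\sigma^{1/4}Y .
\]
For $w=v-v_{\rho_0}$ we have, at almost every time,
\[
 \|w\|_{L^3_x}^3\le\|w\|_{L^2_x}^{3/2}\|w\|_{L^6_x}^{3/2}\lesssim U\bigl(\rho_0\|\nabla v\|_{L^2_x}\bigr)^{1/2}\|\nabla v\|_{L^2_x}^{3/2}\lesssim\sigma^{1/4}\|\nabla v\|_{L^2_x}^2 .
\]
These three estimates and the triangle inequality prove \eqref{claim}.

Thus $F(s)\le\eta(E+F(s'))$ with $\eta=k^{C_0}\sigma^{1/4}$, and $\eta\le1/4$ if $N$ is large. Apply this $2k$ times. Since $F(2)\lesssim4^k$, we get for large $k$
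\[
 F(3/2)\le2\eta E+\eta\,4^{1-2k}F(2)\le3\eta E .
\]
An application of \eqref{p3} with $s=1$ and $s'=3/2$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Take $\psi=2W(2x)$ in \eqref{LEI} and integrate the term $\nabla|u|^2\cdot\nabla\psi$ by parts. By Lemma~\ref{Lflux}, for almost all $t_*\in(-1/4,0)$ and $t\in(t_*-\tau,t_*)$,
\[
 I_{1/2}(0,t_*)-I_{1/2}(0,t)\lessapprox\tau E+\sigma^{1/4}E\lesssim\sigma^{1/4}E .
\]
Next, integrate \eqref{mon} at $y=0$ over $1/2<\rho<1$ with respect to $d\rho/\rho$, and average in time. By \eqref{V} and \eqref{p2},
\[
 \frac1\tau\int_{t_*-\tau}^{t_*}\bigl(I_{1/2}(0,t)-I_1(0,t)\bigr)\,dt\lessapprox\frac\sigma\tau+\sigma E\lesssim\sigma^{1/2}E .
\]
In the rescaled variables, $I_1(0,t)\le\Lambda_k$ for almost all $t\in(-1,0)$, and $\Lambda_{k+1}$ is the essential supremum of $I_{1/2}(0,t_*)$ over $(-1/4,0)$. Hence $\Lambda_{k+1}\le\Lambda_k+k^{C_0-N/8}E_k$. We fix $N$ so that Lemma~\ref{Lflux} holds and $C_0-N/8\le-2$. This proves \eqref{aim}. It follows that $E_{k+1}\le(1+k^{-2})E_k$ for large $k$, so $\sup_kE_k<\infty$.

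Let $c_k$ be the value of $\int_{Q_1}|u|^3$ for the solution rescaled by $\ell=2^{-k}$. Now that $E\lesssim1$, the inequalities \eqref{LEI} and \eqref{p1} give $\int_{Q_1}|\nabla u|^2\lesssim1+c_{k-3}$. The Gagliardo--Nirenberg inequality then yields $c_k\lesssim1+c_{k-3}^{3/4}$, so $c_k$ is bounded. Consequently the rescaled solutions, with the pressure normalized as in Lemma~\ref{Lp}, satisfy \eqref{Mintro} with one constant $M$, and their velocities are bounded in $L^{10/3}(Q_1)$.

Let $\nu$ be the limit of $e$ at the origin. By \eqref{log} and \eqref{energy}, $\|u\cdot\nu\|_{L^2(Q_1)}\lesssim\sigma+\ell^\alpha$. By interpolation, $\|u\cdot\nu\|_{L^3(Q_1)}\to0$ as $k\to\infty$. Thus (F2) applies for large $k$, and the origin is regular.
\end{proof}

\section{Proof of Theorem~\ref{T1}}\label{sec4}

As in \cite{KRZ}, we pass from the limit system to the criterion by compactness. We need the following standard stability property.

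\begin{Lemma}\label{Lstab}
Let $(u^{(j)},p^{(j)})$ be suitable weak solutions in $Q_1$ satisfying \eqref{Mintro}. Suppose that $u^{(j)}\to u$ in $L^3(Q_{1/2})$ and that $u$ is bounded in some $Q_{R_0}$. Then there exists $\rho>0$ such that $|u^{(j)}|\le C_*/\rho$ in $Q_{\rho/2}$ for all large $j$.
\end{Lemma}

\begin{proof}
Let $|u|\le L$ in $Q_{R_0}$, and let $0<2\rho\le R\le\min(R_0,1/2)$. Split $p^{(j)}$ into the Riesz transform part generated by $1_{B_R}u^{(j)}\otimes u^{(j)}$ and a function harmonic in $B_R$. The Calder\'on--Zygmund theorem and the mean value property give
\[
 \frac1{\rho^2}\int_{Q_\rho}\bigl(|u^{(j)}|^3+|p^{(j)}|^{3/2}\bigr)
 \le\frac C{\rho^2}\int_{-\rho^2}^0\int_{B_R}|u^{(j)}|^3+\frac{CM\rho}{R^3}.
\]
The upper limit of the right side as $j\to\infty$ is at most $CL^3R^3+CM\rho R^{-3}$. Choose first $R$ and then $\rho$ so that this is less than $\epsilon_*$, and apply (F1) after rescaling.
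\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Suppose that the statement fails for some $\alpha$ and $M$. Then there are suitable weak solutions $(u^{(j)},p^{(j)})$ in $Q_1$ satisfying \eqref{Mintro}, and unit fields $e^{(j)}$ with $[e^{(j)}]_\alpha\le M$, such that
\begin{equation}\label{contra}
 \int_{Q_1}|u^{(j)}\cdot e^{(j)}|^3\le\frac1j,\qquad\|u^{(j)}\|_{L^\infty(Q_{1/j})}>j .
\end{equation}
By (F3) and the Arzel\`a--Ascoli theorem, along a subsequence $u^{(j)}\to u$ in $L^3(Q_{1/2})$ and $e^{(j)}\to e$ uniformly. Here $u$ is the velocity of a suitable weak solution, $|e|=1$, and $[e]_\alpha\le M$. By \eqref{contra}, $u\cdot e=0$, so the origin is regular for $u$ by Theorem~\ref{T2}. Lemma~\ref{Lstab} now contradicts the second inequality in \eqref{contra}.
\end{proof}

\section{Proof of Theorem~\ref{T3}}\label{sec5}

In the next two lemmas, $(u,p)$ is a suitable weak solution in $Q_1$ with $u\cdot\nabla f=0$, where $f\in C^1(\overline{B_1})$ and $\nabla f(0)\ne0$. After a rotation and an affine change of $f$, we may assume that $f(0)=0$ and $\nabla f(0)=\nu=(0,0,1)$. The first lemma adapts the weight of Chae and Wolf \cite{CW} to curved leaves.

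\begin{Lemma}\label{Lleaf}
For every $\mu\in(0,1/4)$ there is a constant $C$ such that, for all small $\rho$,
\[
 \esssup_{-\rho^2<t<0}\frac1\rho\int_{B_\rho}|u|^2\,dx\le C\rho^{-2\mu}.
\]
\end{Lemma}

\begin{proof}
With $\theta=\rho^2-t$, let
\[
 \Gamma(z,t)=\theta^{-1/2+\mu}\exp\Bigl(-\frac{z^2}{4(1+\mu)\theta}\Bigr),\qquad H=\Bigl(\frac1\theta+\frac{z^2}{\theta^2}\Bigr)\Gamma,\qquad z\in\R .
\]
Direct differentiation gives
\begin{equation}\label{Gamma}
 \Gamma_t+\Gamma_{zz}\le-\frac\mu8H,\qquad|\Gamma_{zz}|+\frac{\Gamma_z^2}\Gamma\le H .
\end{equation}
Let $\eta>0$ be small, and choose $R<1$ so that $|\nabla f-\nu|\le\eta$ in $B_R$. By (F4), for almost every $R'\in(0,R)$ the velocity is bounded near $\partial B_{R'}\times[-1/2,0]$. We can therefore choose $\chi\in C_0^\infty(B_R)$ with $0\le\chi\le1$ and $\chi=1$ near $0$, such that $u$ is bounded on $S=\operatorname{supp}\nabla\chi\times(-1/2,0)$.

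Use $\psi=\chi(x)\Gamma(f(x),t)$ in \eqref{LEI}, with $t_1\in(-1/2,-1/4)$. The term at $t_1$ is bounded independently of $\rho$. Since $u\cdot\nabla f=0$, we have $u\cdot\nabla\psi=\Gamma u\cdot\nabla\chi$. In the viscous term, write $\nabla f=\nu+(\nabla f-\nu)$ and integrate by parts in the first summand only:
\[
 -\int\chi\Gamma_z\nabla|u|^2\cdot\nabla f
 =\int|u|^2\bigl(\chi\Gamma_{zz}\partial_3f+\Gamma_z\partial_3\chi\bigr)-\int\chi\Gamma_z\nabla|u|^2\cdot(\nabla f-\nu).
\]
By \eqref{Gamma}, the terms on the right side of \eqref{LEI} that contain no derivative of $\chi$ add up to at most
\[
 \int_{t_1}^{t_2}\!\!\int\chi\Bigl(\bigl(C\eta-\tfrac\mu8\bigr)H|u|^2+C\eta\,\Gamma|\nabla u|^2\Bigr).
\]
For small $\eta$ the first part is nonpositive and the second is absorbed by the left side. The remaining terms are bounded by
\[
 C\int_S\bigl((1+|\nabla u|+|p|)\Gamma+|\Gamma_z|\bigr).
\]
As $\partial_3f\ge1/2$ in $B_R$, we have $\int_{B_R}\Gamma^3\,dx\le C\theta^{-1+3\mu}$ and $\int_{B_R}|\Gamma_z|\,dx\le C\theta^{-1/2+\mu}$. Both are integrable in time, uniformly in $\rho$. Since $1+|\nabla u|+|p|\in L^{3/2}$, we conclude that $\int\chi\Gamma|u|^2\,dx\le C$ for almost all $t_2\in(t_1,0)$. It remains to note that $\chi\Gamma\ge c\rho^{-1+2\mu}$ on $Q_\rho$.
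\end{proof}

The modulus of continuity of $\nabla f$ is arbitrary. Nevertheless, analyticity of the velocity forces a power rate.

\begin{Lemma}\label{Lloj}
There exist $\beta,R,C>0$ such that $|u_3|\le C|x|^\beta|u|$ almost everywhere in $B_R\times(-1,0)$.
\end{Lemma}

\begin{proof}
Choose $R<1/2$ with $|\nabla f-\nu|\le1/4$ on $\overline{B_R}$. We use the \L ojasiewicz inequality \cite[Theorem~6.4]{BM}: if $g_1,g_2$ are continuous subanalytic functions on a compact subanalytic set $K$ and $g_1^{-1}(0)\subset g_2^{-1}(0)$, then $|g_2|\le C|g_1|^\beta$ on $K$ for some $\beta>0$.

Let $a\not\equiv0$ be an analytic vector field in $B_{1/2}$, and let $P$ be a linear map such that $|Pa|/|a|\to0$ as $x\to0$ in $\{a\ne0\}$. Then
\begin{equation}\label{loj}
 |Pa(x)|\le C|x|^\beta|a(x)|\qquad\text{in }B_R .
\end{equation}
Indeed, take for $K$ the closure of $\{(x,s):|x|\le R,\ a(x)\ne0,\ s|a(x)|^2=|Pa(x)|^2\}$, and take $g_1=|x|^2$ and $g_2=s$.

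By (F4), there is a set $\mathcal T\subset(-1,0)$ of full measure such that, for $t\in\mathcal T$, the field $u(\cdot,t)$ is analytic in $B_{1/2}$ and orthogonal to $\nabla f$ at every point of that ball. We distinguish two cases, and recall that the zero set of a nonzero analytic function has measure zero.

Suppose first that $a=u(\cdot,t_1)\times u(\cdot,t_2)\not\equiv0$ for some $t_1,t_2\in\mathcal T$. Then $a$ is parallel to $\nabla f$ in $B_R$. Thus $|a_3|\ge|a|/2$, and \eqref{loj} applies with $Pa=(a_1,a_2)$. The conclusion follows from $u\cdot a=0$.

Otherwise, either $u=0$ in $B_{1/2}\times\mathcal T$, or all the fields $u(\cdot,t)$ with $t\in\mathcal T$ are pointwise parallel to one field $a=u(\cdot,t_1)\not\equiv0$. Since $a\cdot\nabla f=0$, the inequality \eqref{loj} applies with $Pa=a_3$, and it passes to $u$ wherever $a\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
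If the statement fails, there are suitable weak solutions in $Q_1$ satisfying \eqref{Mintro} and \eqref{contra}, with $\nabla f$ in place of $e^{(j)}$. By (F3), a subsequence converges to a suitable weak solution in $Q_{1/2}$ with $u\cdot\nabla f=0$. Rescale it to $Q_1$ and normalize $f$ as above. Let $\beta$ be given by Lemma~\ref{Lloj}, and apply Lemma~\ref{Lleaf} with $\mu<\min(\beta,1/4)$. For small $\rho$ we get
\[
 \esssup_{-\rho^2<t<0}\frac1\rho\int_{B_\rho}|u_3|^2\,dx\le C\rho^{2\beta-2\mu}.
\]
By Theorem~\ref{T2} with the constant direction $\nu$, the origin is regular for $u$. Lemma~\ref{Lstab} then contradicts the second inequality in \eqref{contra}.
\end{proof}

\end{document}
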